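\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{amsfonts}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Algebraic semigroup algebras]{Recursive matrices and the Kurosh problem for semigroup algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use recursively defined matrices to solve the Kurosh problem for semigroup algebras. For each prime $p$ we construct an infinite $2$-generated semigroup with zero whose contracted algebra is nil over every field of characteristic $p$, as are all its tensor powers. The same construction shows that a field admits a finitely generated non-nilpotent algebra with nil tensor square precisely when it is not formally real. We also prove that a group whose augmentation ideal is the Jacobson radical must be amenable, and that group algebras of $C^{\ast}$-simple groups are semiprimitive.
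\end{abstract}

\maketitle

\section{Introduction}

Two old problems ask whether a finitely generated group $G$ must be finite if its algebra $\kk[G]$ is algebraic (Herstein), or if the augmentation ideal of $\kk[G]$ is the Jacobson radical (Kaplansky); see \cite{kap70}, \cite{pas77}. Recursive matrices have served to test such questions on the Gupta--Sidki and Grigorchuk groups \cite{sid97}, \cite{bar06}. The same two questions arise for a finitely generated semigroup $S$; see \cite{okn91} for the general theory. When $S$ has a zero, the second takes the following form. Must $S$ be finite if the contracted algebra $\kk_{0}[S]$, in which the zero of $S$ is identified with $0$, is radical or even nil?

The difficulty lies in positive characteristic. In characteristic $0$, if the sum of the generators is algebraic of degree $n$, then every product of $n$ generators equals a shorter one, and so $S$ is finite. In any characteristic the radical of a monomial algebra is locally nilpotent \cite{bel-gat96}, \cite{bei-fon98}. The nil algebras of \cite{gol64}, \cite{len-smo07}, \cite{bel-you11} are defined by linear relations and come with no multiplicative basis. To our knowledge, both questions have remained open for semigroups in characteristic $p$.

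Our starting point is the second ring in Sidki's paper \cite{sid09}. Its generators are defined by a matrix recursion which shortens words, and this contraction shows that its non-zero monomials are linearly independent and nilpotent. The sum of the generators is nevertheless transcendental, because each non-zero monomial is represented by just one word.

In Sections 2 and 3 we keep the contraction and the independence of monomials, but let the recursion vary with the level and identify many words. In Section 4 we choose these identifications by solving systems of homogeneous equations. The outcome is a negative answer to both questions.

\begin{theorem}
For every prime $p$ there is an infinite $2$-generated semigroup $S$ with zero such that the following hold over every field $\kk$ of characteristic $p$.\newline
(i) The algebra $\kk_{0}[S]$ is nil and $\kk[S]$ is algebraic.\newline
(ii) All tensor powers of $\kk_{0}[S]$ are nil, and so are the matrix rings and polynomial rings over them.\newline
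(iii) The algebra of every finite direct power of $S$ is algebraic.
\end{theorem}

Part (ii) bears on a question of Puczy\l owski \cite{puc93}: can a finitely generated algebra with nil tensor square fail to be nilpotent? This is impossible over an ordered field. Smoktunowicz \cite{smo14} constructed examples over algebraically closed fields, in which $A\otimes A^{op}$ is also nil. We determine all the fields over which the tensor square can be nil, and we reach the higher powers.

\begin{theorem}
Let $\kk$ be a field.\newline
(i) There is a finitely generated non-nilpotent $\kk$-algebra $A$ with $A\otimes_{\kk}A$ nil if and only if $-1$ is a sum of squares in $\kk$.\newline
(ii) If $\kk$ has positive characteristic or contains a totally imaginary number field, then $A$ can be chosen with all its tensor powers nil.
\end{theorem}

We do not settle the two problems for groups. Section 5 restricts the possible counterexamples, by a separate argument which does not involve recursion.

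\begin{theorem}
Let $\kk$ be any field, $G$ a group and $J$ the Jacobson radical of $\kk[G]$.\newline
(i) If $J$ is the augmentation ideal, then $G$ is amenable.\newline
(ii) If $G$ is $C^{\ast}$-simple, then $J=0$.
\end{theorem}

Several ingredients are borrowed. Recursions depending on the level go back to Grigorchuk \cite{gri84}. Our graphs are a variant of the flower automata of the theory of codes \cite{bpr10}. Playing polynomially many conditions on a generic element against exponentially many words is Golod's idea \cite{gol64}, and imposing the conditions on nested blocks of growing length is in the spirit of \cite{len-smo07}.

\section{Tree indexed spaces and level dependent recursions}

Let $F=\kk\langle x,y\rangle$ be the free algebra with $1$. Let $\eps:F\rightarrow\kk$ be the constant term and $F^{+}$ its kernel. Homomorphisms are applied to matrices entry by entry.

Consider finite sets $Y_{1},Y_{2},\ldots$ and unital homomorphisms $\psi_{n}:F\rightarrow M_{Y_{n}}(F)$. Put $\Psi_{0}=id$ and
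\begin{equation*}
\Psi_{n}=\psi_{n}\circ\cdots\circ\psi_{1}:F\rightarrow M_{Y_{1}\times\cdots\times Y_{n}}(F).
\end{equation*}
The sets $Y_{1}\times\cdots\times Y_{n}$ are the levels of a rooted tree. Let $V_{n}$ be the vector space having the $n$th level for basis, and let $a\in F$ act on the row vectors of $V_{n}$ by the scalar matrix $\eps\Psi_{n}(a)$. Denote by $R$ and $R^{+}$ the images of $F$ and $F^{+}$ in $\prod_{n\geq0}End_{\kk}(V_{n})$. Then $R=\kk\oplus R^{+}$. When all the $\psi_{n}$ are equal, the generators of $R$ are functionally recursive matrices as in \cite{sid09}.

We will use recursions of one particular shape.

\begin{definition}
A datum is a pair $(f,M)$, where $f=\sum f(w)w\in F$ is a non-zero homogeneous polynomial of degree $h\geq1$ and $M\geq h+3$ is an integer. Put $L=h+3$ and $\ell=L+M$. The graph of the datum consists of\newline
1. a directed path $o_{L}\rightarrow o_{L+1}\rightarrow\cdots\rightarrow o_{\ell}=o_{0}$, whose $M$ edges are labeled $x$;\newline
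2. for each $z\in\{x,y\}$ and each word $w$ with $f(w)\neq0$, a directed path from $o_{0}$ to $o_{L}$ labeled $yzwy$, having its own $L-1$ interior vertices.\newline
The paths in 2 are called petals. The second edge of the petal $yzwy$ has weight $f(w)z\in F$, and all other edges have weight $1$.
\end{definition}

Let $Y$ be the vertex set of this graph. For $z\in\{x,y\}$ let $\psi(z)_{ij}$ be the weight of the edge from $i$ to $j$ labeled $z$, or $0$ if there is no such edge. This defines $\psi:F\rightarrow M_{Y}(F)$, of the form
\begin{equation*}
\psi(x)=A+A^{\prime}x,\qquad\psi(y)=B+B^{\prime}y
\end{equation*}
with scalar matrices $A,A^{\prime},B,B^{\prime}$. For a word $v$, the entry $\psi(v)_{ij}$ is the sum of the weights of the paths from $i$ to $j$ labeled $v$, the weight of a path being the product of the weights of its edges.

Every vertex has a \textit{phase} in $\mathbb{Z}/\ell\mathbb{Z}$, such that $o_{i}$ has phase $i$ and each edge raises the phase by $1$. We read the index of $o_{i}$ modulo $\ell$. A phase other than $1,\ldots,L-1$ belongs to exactly one vertex.

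\begin{lemma}\label{basic}
(i) A path is determined by its label and its two ends. If it contains no entire petal, it is determined by its length and its two ends.\newline
(ii) (Contraction) For a word $v$ of length $n$, the non-zero entries of $\psi(v)$ are scalar multiples of words of length $\lfloor n/\ell\rfloor$ or $\lceil n/\ell\rceil$.\newline
(iii) We have $\eps(\psi(a)_{o_{0},o_{0}})=\eps(a)$ for all $a\in F$.\newline
(iv) The matrices $\eps\psi(1),\eps\psi(x),\eps\psi(y)$ are linearly independent.
\end{lemma}

\begin{proof}
(i) The first vertex and the length fix all phases along the path. A petal which is traversed only in part has an end of the path in its interior. A petal which is traversed entirely is determined by its label.

(ii) The edges of non-constant weight are those from phase $1$ to phase $2$. There is exactly one among any $\ell$ consecutive edges.

(iii) A closed path of positive length contains such an edge.

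(iv) Compare the entries on the diagonal, at the edge $o_{L}\rightarrow o_{L+1}$, and at the first edge of a petal.
\end{proof}

From now on each $\psi_{n}$ comes from a datum $(f_{n},M_{n})$.

\begin{proposition}\label{ring}
(i) Each algebra $\eps\Psi_{n}(F^{+})$ is nilpotent. For every $a\in F$, the entries of $\Psi_{n}(a)$ have degree at most $1$ when $n$ is large.\newline
(ii) The kernel of $F\rightarrow R$ is $\bigcup_{n}\ker\Psi_{n}$.\newline
(iii) The algebra $R^{+}$ is not nilpotent.
\end{proposition}

\begin{proof}
(i) Both assertions follow from Lemma \ref{basic}(ii).

(ii) Suppose $\Psi_{n}(a)=0$. Then $\Psi_{j}(a)=0$ for $j\geq n$, while for $j<n$ the matrix $\eps\Psi_{j}(a)$ is a submatrix of $\eps\Psi_{n}(a)$, by Lemma \ref{basic}(iii). So $a$ vanishes in $R$. Conversely, let $a$ vanish in $R$ and take $n$ as in (i). The entries of $\Psi_{n}(a)$ are annihilated by $\eps\psi_{n+1}$, so they are zero by Lemma \ref{basic}(iv).

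(iii) Choose $w_{n}$ with $f_{n}(w_{n})\neq0$ and consider the substitution
\begin{equation*}
\lambda_{n}:z\rightarrow yzw_{n}yx^{M_{n}}\qquad(z=x,y).
\end{equation*}
For a word $v$, the $(o_{0},o_{0})$ entry of $\psi_{n}(\lambda_{n}(v))$ is a non-zero multiple of $v$. Put $v_{n}=\lambda_{1}\circ\cdots\circ\lambda_{n}(x)$. Some entry of $\Psi_{n}(v_{n})$ is a non-zero multiple of $x$, and hence $\eps\Psi_{n+1}(v_{n})\neq0$. The lengths of the $v_{n}$ are unbounded.
\end{proof}

\section{A $2$-generated semigroup ring}

In this section all coefficients of all the $f_{n}$ are $0$ or $1$. By Lemma \ref{basic}(i), for every word $v$ the non-zero entries of $\Psi_{n}(v)$ are then words, and they do not depend on the field.

\begin{lemma}\label{disjoint}
Let $v,v^{\prime}$ be words. If $\Psi_{n}(v)$ and $\Psi_{n}(v^{\prime})$ have the same non-zero entry in some position, then $|v|=|v^{\prime}|$ and $\Psi_{n}(v)=\Psi_{n}(v^{\prime})$.
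\end{lemma}

\begin{proof}
We use induction on $n$, for all sequences of data at once. The case $n=0$ is clear. Write $\Psi_{n}=\Psi^{\prime}\circ\psi$ with $\psi=\psi_{1}$. There are vertices $i,j$ such that $u=\psi(v)_{ij}$ and $u^{\prime}=\psi(v^{\prime})_{ij}$ are words and $\Psi^{\prime}(u),\Psi^{\prime}(u^{\prime})$ have the same non-zero entry in some position. Thus $|u|=|u^{\prime}|$ and $\Psi^{\prime}(u)=\Psi^{\prime}(u^{\prime})$.

Let $\pi,\pi^{\prime}$ be the paths from $i$ to $j$ labeled $v,v^{\prime}$. Their lengths are congruent modulo $\ell$, and they contain equally many edges of non-constant weight. Therefore $|v|=|v^{\prime}|$. If $\pi$ contains no entire petal, then $v=v^{\prime}$ by Lemma \ref{basic}(i).

Otherwise, cut both paths at the first visit to $o_{0}$ and at the last visit to $o_{L}$. By Lemma \ref{basic}(i) again,
\begin{equation*}
v=v_{1}cv_{2},\qquad v^{\prime}=v_{1}c^{\prime}v_{2},
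\end{equation*}
where $c,c^{\prime}$ label paths from $o_{0}$ to $o_{L}$. The first and the $L$th letters of $c$ and of $c^{\prime}$ are $y$. On any path, two edges labeled $y$ which are $L-1$ places apart must be the first and last edges of a petal, because consecutive petals are separated by $M\geq L$ edges labeled $x$. So every path labeled $v$ or $v^{\prime}$ has the same phases as $\pi$.

It follows that $\psi(v)$ and $\psi(v^{\prime})$ have their non-zero entries in the same positions $(i^{\prime},j^{\prime})$, namely those with $\psi(v_{1})_{i^{\prime},o_{0}}\neq0$ and $\psi(v_{2})_{o_{L},j^{\prime}}\neq0$. The weight of a path is the word formed by the letters it reads from phase $1$ to phase $2$. Hence these entries all equal $u$ in $\psi(v)$, and all equal $u^{\prime}$ in $\psi(v^{\prime})$. Now apply $\Psi^{\prime}$.
\end{proof}

Let $\mu(R)$ be the multiplicative semigroup generated by the images of $x$ and $y$. It contains $0$, since $\psi_{1}(x^{\ell})=0$ for the period $\ell$ of the first datum.

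\begin{proposition}\label{semigroup}
The semigroup $S=\mu(R)$ is infinite and does not depend on $\kk$. Moreover, $R^{+}\cong\kk_{0}[S]$.
\end{proposition}

\begin{proof}
The first assertions follow from Proposition \ref{ring}(ii),(iii). A linear relation among distinct non-zero elements of $S$ gives, for some $n$, the same relation among distinct non-zero matrices $\Psi_{n}(v)$. The products of a matrix unit and a word form a basis of the matrix ring over $F$. By Lemma \ref{disjoint} our matrices have disjoint supports in this basis, so the relation is trivial.
\end{proof}

\section{Nil tensor powers}

Let $C$ be a commutative $\kk$-algebra. The ring $M_{d}(C\otimes F^{\otimes r})$ is graded by $\mathbb{N}^{r}$, and the component of degree $0$ of an element is its \textit{constant term}. For an element $u$, let $u^{(i)}$ be the result of applying $\eps$ to the $i$th tensor factor. If $\Psi$ is the composite of the recursions of finitely many data, we write $\Psi(u)$ for the result of applying $\Psi$ to all $r$ factors. It is a larger matrix over the same ring $C\otimes F^{\otimes r}$.

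Our aim is to make $\Psi(u)$ invertible whenever the constant term of $u$ is invertible. We do this by induction on $r$, with contraction reducing the inductive step to matrices of degree at most $1$ in each factor.

\subsection{The equations for one level}

\begin{proposition}\label{equations}
Let $k_{0}$ be a subring of $\kk$ and $C=\kk[\xi_{1},\ldots,\xi_{e}]$. Let $b\in M_{d}(C\otimes F^{\otimes r})$ have coefficients in $k_{0}$, zero constant term and degree at most $1$ in each factor. Suppose that $1-b^{(i)}$ is invertible for $1\leq i\leq r$. Then there is a constant $c$, and for each $h\geq2$ an integer $M\geq h+3$ and a system $\mathcal{E}_{h}$ of forms over $k_{0}$ in the $2^{h}$ unknowns $f(w)$, $|w|=h$, such that:\newline
(i) $\mathcal{E}_{h}$ consists of at most $h^{c}$ forms, of degrees between $1$ and $r$;\newline
(ii) if $k_{0}=\mathbb{Z}$, their coefficients have absolute value at most $2^{ch}$;\newline
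(iii) if $f\neq0$ is a common zero of $\mathcal{E}_{h}$ over $\kk$ and $\psi$ is the recursion of $(f,M)$, then $\psi(1-b)$ is invertible.
\end{proposition}

The proof occupies this subsection. Choose $\nu\geq1$ such that each
\begin{equation*}
g_{i}=(1-b^{(i)})^{-1}
\end{equation*}
has degree less than $\nu$ in each factor. In the graded completion, $g_{i}=\sum_{n\geq0}(b^{(i)})^{n}$. Put
\begin{equation*}
L=h+3,\qquad M=r\nu L+1,\qquad\ell=L+M.
\end{equation*}
Call the intervals $[n\ell,n\ell+L]$, $n\in\mathbb{Z}$, \textit{petal intervals}. An integer is \textit{inner} if it lies in the interior of one of them. A point of $\mathbb{Z}^{r}$ is \textit{clear} if none of its coordinates is inner. One may picture $r$ particles moving in the graph; at a clear point none of them is inside a petal.

Write $b=\sum b_{v}$, where $b_{v}$ has degree $v\in\{0,1\}^{r}\setminus\{0\}$. A \textit{walk} is a sequence $P_{0},\ldots,P_{n}$ in $\mathbb{Z}^{r}$, with $n\geq1$, whose steps lie in $\{0,1\}^{r}\setminus\{0\}$. Its \textit{value} is $b_{P_{1}-P_{0}}\cdots b_{P_{n}-P_{n-1}}$. Let $E(P,Q)$ be the sum of the values of those walks from $P$ to $Q$ for which none of $P_{1},\ldots,P_{n-1}$ is clear. It is homogeneous of degree $Q-P$. We write $P(j)$ for the $j$th coordinate of $P$.

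\begin{lemma}\label{short}
If $Q(j)-P(j)>M$ for some $j$, then $E(P,Q)=0$.
\end{lemma}

\begin{proof}
We cut each of the walks in question into pieces. The first cut is made after the first step. Suppose a cut has been made at $P^{\prime}\neq Q$. Then $P^{\prime}$ is not clear. Let $i$ be the least index with $P^{\prime}(i)$ inner, and let $P^{\prime}(i)+n$ be the right end of the petal interval containing it, so that $1\leq n<L$. Make the next cut at the first point $P^{\prime\prime}$ of the walk with $P^{\prime\prime}(i)=P^{\prime}(i)+n$, or at $P^{\prime\prime}=Q$ if there is no such point. Call the piece from $P^{\prime}$ to $P^{\prime\prime}$ a \textit{stage of index} $i$.

Group the walks according to their sequence of cut points. Before the end of a stage of index $i$, the $i$th coordinate is inner, so the requirement of avoiding clear points places no restriction on the stage. Hence the stages of the walks in one group vary independently. The sum of the values of the possible stages from $P^{\prime}$ to $P^{\prime\prime}$ is the component of degree $P^{\prime\prime}-P^{\prime}$ of
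\begin{equation*}
\bigl(g_{i}(b-b^{(i)})\bigr)^{n}\qquad\text{or}\qquad\bigl(g_{i}(b-b^{(i)})\bigr)^{n^{\prime}}g_{i},
\end{equation*}
according as $P^{\prime\prime}(i)-P^{\prime}(i)$ equals $n$ or some $n^{\prime}<n$. Both expressions have degree at most $\nu L$ in each factor. Thus a group contributes zero unless each of its stages advances each coordinate by at most $\nu L$.

Suppose a group of the latter kind has more than $r$ stages. Two of the first $r+1$ have the same index $i$. The $i$th coordinates of their starting points lie in the interiors of different petal intervals, so they differ by more than $M$. But these points are at most $r$ stages apart, and $r\nu L<M$; a contradiction. So there are at most $r$ stages, and $Q(j)-P(j)\leq1+r\nu L=M$ for all $j$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{equations}.}

Let $P\neq Q$ be clear points with $0\leq Q(i)-P(i)\leq M$ for all $i$. Each interval $[P(i),Q(i)]$ contains at most one petal interval. Let $H$ be the set of indices $i$ for which it contains one, and denote that one by $[P(i)+\alpha_{i},Q(i)-\beta_{i}]$. For $z=(z_{i})\in\{x,y\}^{H}$ put
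\begin{equation*}
\gamma_{i}=x^{\alpha_{i}}\,yz_{i}fy\,x^{\beta_{i}}\quad(i\in H),\qquad\gamma_{i}=x^{Q(i)-P(i)}\quad(i\notin H).
\end{equation*}
Let $\langle\ ,\ \rangle$ be the bilinear form on $F^{\otimes r}$ for which the tensor products of words are orthonormal, and set
\begin{equation*}
T(P,Q,z)=\langle E(P,Q),\gamma_{1}\otimes\cdots\otimes\gamma_{r}\rangle\in M_{d}(C).
\end{equation*}
The coefficient of a monomial in the $\xi$'s, in an entry of this matrix, is a form of degree $|H|$ in the $f(w)$. Let $\mathcal{E}_{h}$ consist of all these forms, for all $P,Q,z$ with $H\neq\emptyset$.

(i) The matrix $T(P,Q,z)$ depends only on $Q-P$, $H$, $(\alpha_{i})$ and $z$. There are at most $2^{r}(M+2)^{2r}$ possibilities for these. A walk from $P$ to $Q$ has at most $rM$ steps. So if $b$ has degree $\delta$ in the $\xi$'s, each matrix supplies at most $d^{2}(\delta rM+1)^{e}$ forms. As $M$ is linear in $h$, the total is bounded by a polynomial in $h$.

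(ii) The sum of the absolute values of all coefficients of all entries is a submultiplicative norm. The coefficients of our forms are bounded by $\Vert E(P,Q)\Vert\leq\sum_{n\leq rM}\Vert b\Vert^{n}$.

(iii) Regard $\psi(u)$ as a matrix with rows and columns indexed by $Y^{r}$ and entries in $M_{d}(C\otimes F^{\otimes r})$. If $u$ is homogeneous of degree $v$, a row of phase $P$ in $\psi(u)$ is supported on columns of phase $P+v$. If $P$ is clear, there is only one index $o_{P}\in Y^{r}$ of phase $P$. For $P,Q$ as above, the definition of $\psi$ gives
\begin{equation*}
\psi(E(P,Q))_{o_{P},o_{Q}}=\sum_{z}T(P,Q,z)\,z_{1}\otimes\cdots\otimes z_{r},
\end{equation*}
where $z_{i}=1$ for $i\notin H$. Thus, when $H\neq\emptyset$, the whole row $o_{P}$ of $\psi(E(P,Q))$ is zero.

Let $c_{v}$ be the component of degree $v$ of the series $\sum_{n\geq0}b^{n}$. We claim that $\psi(c_{v})=0$ if $v(j)\geq2M+2\ell$ for some $j$. Fix a row and choose $P\in\mathbb{Z}^{r}$ representing its phase. The element $c_{v}$ is the sum of the values of all walks from $P$ to $P+v$. Cutting these at their intermediate clear points, we find
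\begin{equation}\label{cut}
c_{v}=\sum E(P_{0},P_{1})E(P_{1},P_{2})\cdots E(P_{n-1},P_{n}),
\end{equation}
where $P_{0}=P$, $P_{n}=P+v$ and $P_{1},\ldots,P_{n-1}$ are clear.

Consider a non-zero term of (\ref{cut}). By Lemma \ref{short}, each of its factors advances each coordinate by at most $M$. So $P_{n-1}(j)-P_{1}(j)\geq2\ell$, and $[P_{1}(j),P_{n-1}(j)]$ contains a petal interval. Since the intermediate points are clear, this petal interval lies in $[P_{m-1}(j),P_{m}(j)]$ for some $m$ with $2\leq m\leq n-1$. In the image under $\psi$ of the product of the first $m-1$ factors, our row is supported on the single column $o_{P_{m-1}}$. The row $o_{P_{m-1}}$ of $\psi(E(P_{m-1},P_{m}))$ is zero. This proves the claim.

Hence only finitely many $\psi(c_{v})$ are non-zero. We have $c_{0}=1$ and $c_{v}=\sum_{w}b_{w}c_{v-w}=\sum_{w}c_{v-w}b_{w}$ for $v\neq0$. Therefore $\sum_{v}\psi(c_{v})$ is the inverse of $\psi(1-b)$. \qed

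\subsection{Solving the equations}

We consider three cases, each with a subring $k_{0}$ of $\kk$ and a range for $r$:
\begin{itemize}
\item[(A)] $\kk$ has characteristic $p$, $k_{0}=\mathbb{F}_{p}$ and $r$ is arbitrary;
\item[(B)] $k_{0}$ is a totally imaginary number field and $r$ is arbitrary;
\item[(C)] $\kk$ has characteristic $0$, $-1$ is a sum of squares in $\kk$, $k_{0}=\mathbb{Z}$ and $r\leq2$.
\end{itemize}

\begin{lemma}\label{zeros}
Fix $r$ and $c$, and let $h$ be sufficiently large. In each of the three cases, a system of forms over $k_{0}$ in $2^{h}$ unknowns which satisfies (i) and (ii) of Proposition \ref{equations} has a non-trivial zero over $\kk$. The zero can be taken over $k_{0}$, except possibly in case (C) with $r=2$. In case (A) its coordinates can be taken in $\{0,1\}$.
\end{lemma}

\begin{proof}
(A) Substitute $f(w)=\eta_{w}^{p-1}$. The sum of the degrees becomes at most $(p-1)rh^{c}<2^{h}$. By Chevalley's theorem there is a non-trivial zero $\eta$ over $\mathbb{F}_{p}$.

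(B) We use the following quantitative form of Peck's theorem \cite{pec49}, \cite{lee-sch83}, \cite{woo98}. For a totally imaginary number field and a degree $\delta$ there is a constant $\kappa$ such that any $m$ forms of degree $\delta$ in more than $\kappa m^{\kappa}$ variables have a common non-trivial zero in that field. Apply this after raising our forms to powers, so that all have degree $r!$.

(C) For $r=1$ this is linear algebra. Let $r=2$ and write $\theta_{0}^{2}+\cdots+\theta_{s}^{2}=0$ in $\kk$, with $\theta_{0}=1$. On squaring the linear forms and enlarging $c$ to a suitable integer, we may assume that the system is a tuple $q$ of $m$ quadratic forms, $1\leq m\leq h^{c}$. Let $q(v,v^{\prime})=q(v+v^{\prime})-q(v)-q(v^{\prime})$. Put
\begin{equation*}
\beta=m(c+4)h,\qquad\tau=2s\beta^{2}+1.
\end{equation*}
On vectors with coordinates in $\{0,\pm1\}$, each of the tuples $q(v)$ and $q(v,v^{\prime})$ takes at most $2^{\beta}$ values.

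For large $h$ there are $\tau$ disjoint sets of $\tau\beta+1$ unknowns. We choose successively non-zero vectors $v_{1},\ldots,v_{\tau}$ with coordinates in $\{0,\pm1\}$, supported on the respective sets, such that $q(v_{i},v_{j})=0$ for $i<j$. To find $v_{j}$, note that two of the $2^{\tau\beta+1}$ vectors $v$ with coordinates $0,1$ supported on the $j$th set give the same values $q(v_{i},v)$ for all $i<j$, and take their difference.

For $I\subseteq\{1,\ldots,\tau\}$ let $v_{I}=\sum_{i\in I}v_{i}$, so that $q(v_{I})=\sum_{i\in I}q(v_{i})$. Since
\begin{equation*}
\binom{\tau}{\beta}\geq(\tau/\beta)^{\beta}>2^{\beta}s^{\beta}\beta!,
\end{equation*}
more than $s^{\beta}\beta!$ sets $I$ of size $\beta$ have the same value $q(v_{I})$. By the sunflower lemma \cite{erd-rad60}, some $s+1$ of them have all their pairwise intersections equal. Removing this intersection leaves disjoint non-empty sets $I_{0},\ldots,I_{s}$ with equal values $q(v_{I_{j}})$. Then $v=\sum_{j}\theta_{j}v_{I_{j}}$ is non-zero and
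\begin{equation*}
q(v)=(\theta_{0}^{2}+\cdots+\theta_{s}^{2})\,q(v_{I_{0}})=0.\qedhere
\end{equation*}
\end{proof}

\subsection{Induction on the number of factors}

\begin{lemma}\label{transfer}
Let $\Psi$ be the composite of the recursions of finitely many data, and let $u\in M_{d}(C\otimes F^{\otimes r})$.\newline
(i) If $u$ has constant term $1$, then the constant term of $\Psi(u)$ is unipotent.\newline
(ii) If $u^{(i)}$, regarded as a matrix over $C\otimes F^{\otimes(r-1)}$, becomes invertible under $\Psi$, then $\Psi(u)^{(i)}$ is invertible.
\end{lemma}

\begin{proof}
The algebra $N=\eps\Psi(F^{+})$ is nilpotent. The constant term of $\Psi(u)$ lies in $M_{d}(C)\otimes(\kk\oplus N)^{\otimes r}$ and is congruent to $1$ modulo the nilpotent ideal generated by the $r$ copies of $N$. This gives (i).

For (ii), let $B$ be the matrix ring in which the image $u^{\prime}$ of $u^{(i)}$ lies. Up to the order of the factors, $\Psi(u)^{(i)}$ lies in $(\kk\oplus N)\otimes B$ and is congruent to $1\otimes u^{\prime}$ modulo the nilpotent ideal $N\otimes B$.
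\end{proof}

\begin{proposition}\label{invert}
Suppose we are in case (A), (B) or (C), and let $d,\delta\geq1$. There is a non-empty finite sequence of data, with composite $\Psi$, having the following property. If $C$ is a commutative $\kk$-algebra and $u\in M_{d}(C\otimes F^{\otimes r})$ has invertible constant term and degree at most $\delta$ in each factor, then $\Psi(u)$ is invertible. The coefficients of the data can be restricted as in Lemma \ref{zeros}.
\end{proposition}

\begin{proof}
For $r=0$ take the datum $(x,4)$. Let $r\geq1$ and assume the result for $r-1$.

After multiplying by the inverse of the constant term, we may suppose that $u$ has constant term $1$. By specialization it suffices to treat the generic such matrix. So let all the other coefficients of $u$ be independent variables $\xi_{1},\ldots,\xi_{e}$.

Let $\Psi^{\prime}$ be the composite given for $r-1$, $d$, $\delta$. It is defined over $k_{0}$ in all three cases, and it makes every $u^{(i)}$ invertible. Both properties persist if we append copies of the datum $(x,4)$. By contraction we may therefore assume that $u^{\prime}=\Psi^{\prime}(u)$ has degree at most $1$ in each factor.

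By Lemma \ref{transfer}(i), the constant term $u_{0}^{\prime}$ of $u^{\prime}$ is invertible over $k_{0}[\xi_{1},\ldots,\xi_{e}]$. Put
\begin{equation*}
b=1-(u_{0}^{\prime})^{-1}u^{\prime}.
\end{equation*}
Each $1-b^{(i)}=(u_{0}^{\prime})^{-1}(u^{\prime})^{(i)}$ is invertible by Lemma \ref{transfer}(ii), so Proposition \ref{equations} applies to $b$. For large $h$, Lemma \ref{zeros} provides a datum whose recursion $\psi$ makes $1-b$ invertible. Then $\Psi=\psi\circ\Psi^{\prime}$ makes $u$ invertible.
\end{proof}

\begin{proposition}\label{nil}
In each of the cases (A), (B), (C) there is an infinite sequence of data whose ring $R$ has the following property. For all $r$ in the allowed range, all $d$ and all commutative $\kk$-algebras $C$, every element of $M_{d}(C\otimes R^{\otimes r})$ with zero constant term is nilpotent. In case (A), the data have coefficients in $\{0,1\}$ and depend only on $p$.
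\end{proposition}

\begin{proof}
We build the sequence in finite portions. At step $n$ put $r_{n}=n$ in cases (A), (B), and $r_{n}=2$ in case (C). Suppose the data chosen so far have composite $\Psi^{\prime}:F\rightarrow M_{m}(F)$. Append the data given by Proposition \ref{invert} for $r_{n}$ factors, size $nm^{r_{n}}$ and degree $n$. In case (A) we carry this out over $\mathbb{F}_{p}$; this suffices, because $C$ is arbitrary.

Lift a given element to $a\in M_{d}(C\otimes F^{\otimes r})$ with zero constant term. Take $n$ at least as large as $d$, $r$ and the degree of $a$. On bordering $a$ with zeros and adding tensor factors $1$, we may assume $d=n$ and $r=r_{n}$.

Let $t$ be a new central variable. By Lemmas \ref{basic}(ii) and \ref{transfer}(i), the matrix $\Psi^{\prime}(1-ta)$ has degree at most $n$ in each factor and has invertible constant term over $C[t]$. Let $\Psi$ be the composite at the end of step $n$. Then $1-t\Psi(a)$ has an inverse which is polynomial in $t$. This inverse must be $\sum_{j}t^{j}\Psi(a)^{j}$, so $\Psi(a^{j})=0$ for some $j$.

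Since $\kk$ is a field, the kernel of $\Psi^{\otimes r}$ is the sum of the spaces $F\otimes\cdots\otimes\ker\Psi\otimes\cdots\otimes F$, and this description persists after tensoring with $M_{d}(C)$. By Proposition \ref{ring}(ii), $a^{j}$ vanishes in $M_{d}(C\otimes R^{\otimes r})$.
\end{proof}

\noindent\textbf{Proof of Theorem 1.}

Take $R$ from case (A) of Proposition \ref{nil} and let $S=\mu(R)$. By Proposition \ref{semigroup}, $S$ is infinite, depends only on $p$, and $\kk_{0}[S]\cong R^{+}$. Elements of $(R^{+})^{\otimes r}$ have zero constant term, which gives (ii) and the first half of (i).

Every element of $R^{\otimes j}$ is a scalar plus a nilpotent element, and so is algebraic. Since $\kk[S]\cong\kk\times\kk_{0}[S]$, the algebra $\kk[S]^{\otimes r}$ of the $r$th direct power of $S$ embeds in a finite direct product of algebras $R^{\otimes j}$ with $0\leq j\leq r$. This proves (iii) and the rest of (i). \qed

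\medskip
\noindent\textbf{Proof of Theorem 2.}

For the existence statements take $A=R^{+}$ and apply Propositions \ref{ring}(iii) and \ref{nil}.

The converse in (i) is the known argument for ordered fields. Let $a_{1},\ldots,a_{m}$ generate $A$ and suppose $(\sum a_{i}\otimes a_{i})^{n}=0$. For every linear form $\varphi$ on $A$ we obtain $\sum_{w}\varphi(w)^{2}=0$, where $w$ runs over the $m^{n}$ products of $n$ generators. If $-1$ is not a sum of squares, all $\varphi(w)$ vanish, and so $A^{n}=0$. \qed

\section{Radicals of group algebras}

Bartholdi \cite{bar19} showed that over a non-amenable group a free module of finite rank can be embedded in one of smaller rank. We build such an embedding in the manner of an expander code \cite{sip-spi96}, arranging that it is surjective modulo the radical.

Let $\rho$ be the right regular representation of $G$ on $\ell^{2}(G)$. By Kesten's criterion \cite{kes59}, a non-amenable group has finite averages $\frac{1}{N}\sum\rho(g_{j})$ of norm less than $1$. On taking powers, it has such averages of arbitrarily small norm.

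\begin{lemma}\label{code}
Let $G$ be non-amenable. Then $J$ does not contain elements $a_{1},\ldots,a_{N}$, each having $1$ in its support, such that
\begin{equation}\label{small}
\Bigl\Vert\sum_{i}\ \sum_{1\neq t\in\supp a_{i}}\rho(t)\Bigr\Vert\leq N/4.
\end{equation}
\end{lemma}

\begin{proof}
Suppose it does, and let $m$ bound the sizes of the supports. Choose $g_{1},\ldots,g_{N^{\prime}}$ with $\Vert\sum\rho(g_{j})\Vert\leq N^{\prime}/(8m)$, and put $n=NN^{\prime}$. Let $K$ be a finite extension of $\kk$ with at least $2n$ elements. A Vandermonde matrix supplies $2n$ linear forms $\alpha_{ij},\beta_{ij}$ on $K^{n+1}$, any $n+1$ of which are independent. Define a homomorphism of left $\kk[G]$-modules
\begin{equation*}
\varphi:K[G]^{n+1}\rightarrow K[G]^{n},\qquad\varphi(u)_{ij}=\alpha_{ij}(u)+\beta_{ij}(u)a_{i}g_{j}.
\end{equation*}
It is surjective modulo $J$, and hence surjective by Nakayama's lemma.

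Suppose $\varphi(u)=0$, where $u=\sum_{v}vu_{v}$, $u_{v}\in K^{n+1}$, has non-empty finite support $B\subset G$. Let $v\in B$. The coefficient of $v$ in $\varphi(u)_{ij}$ shows that $\alpha_{ij}(u_{v})=0$, unless $vg_{j}^{-1}t^{-1}\in B$ for some $t\in\supp a_{i}$. The coefficient of $vg_{j}$ shows that $\beta_{ij}(u_{v})=0$, unless $vg_{j}\in B$, or $vt^{-1}\in B$ for some $t\neq1$ in $\supp a_{i}$.

The number of $v\in B$ with $vg\in B$ is $\langle\rho(g)1_{B},1_{B}\rangle$. So the numbers of exceptions of these three kinds, summed over $i,j,t$ and averaged over $v\in B$, are at most $n/8$, $n/8$ and $n/4$. For some $v\in B$, therefore, at least $3n/2>n$ of our forms vanish at $u_{v}$. This forces $u_{v}=0$; a contradiction.

Thus $\varphi$ is an isomorphism between free $\kk[G]$-modules of different finite ranks. Tensoring with the trivial module shows that this is impossible.
\end{proof}

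\noindent\textbf{Proof of Theorem 3.}

(i) Suppose $G$ is non-amenable and take an average of operators $\rho(s_{i})$ of norm less than $1/5$. Fewer than a fifth of the $s_{i}$ equal $1$. Discarding these does not increase the norm of the sum, because all matrix coefficients are non-negative. The remaining elements $a_{i}=1-s_{i}$ satisfy (\ref{small}), so they do not all lie in $J$.

(ii) We may assume $G\neq1$, and then $G$ is non-amenable. By a theorem of Haagerup \cite{haa16} and Kennedy \cite{ken20}, for every finite $T\subset G\setminus\{1\}$ and every $\eta>0$ there are $h_{1},\ldots,h_{N}\in G$ with
\begin{equation*}
\Bigl\Vert\sum_{i}\rho(h_{i}th_{i}^{-1})\Bigr\Vert<\eta N\qquad\text{for all }t\in T.
\end{equation*}
If $J\neq0$, choose $a\in J$ with $1\in\supp a$. Take $T=\supp a\setminus\{1\}$ and $\eta=1/(4|\supp a|)$. The elements $a_{i}=h_{i}ah_{i}^{-1}$ contradict Lemma \ref{code}. \qed

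\section{Final comments}

Theorem 3(i) excludes all Golod--Shafarevich groups as counterexamples in Kaplansky's problem, since they are non-amenable \cite{ers11}. Theorem 3(ii) applies, in every characteristic, to the non-cyclic free Burnside groups of large odd exponent \cite{ols-osi14}. Our construction does not extend to groups as it stands: it depends on sending to zero every word which cannot be read in the graph. Is there an infinite finitely generated amenable group whose modular augmentation ideal is nil?

Our data change with the level, so we do not claim that the generators of $R$ are finite-state or functionally recursive in the strict sense of \cite{sid09}. We have also made no attempt to control growth. Can a finitely generated infinite dimensional algebra with all tensor powers nil have finite Gelfand--Kirillov dimension?

The restriction $r\leq2$ in case (C) comes from the need to solve the equations. It would be of interest to know whether Theorem 2(ii) holds over every field which is not formally real.

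\begin{thebibliography}{99}

\bibitem{bar06} L. Bartholdi, Branch rings, thinned rings, tree enveloping rings, Israel J. Math. 154 (2006), 93--139.

\bibitem{bar19} L. Bartholdi, Amenability of groups is characterized by Myhill's theorem, with an appendix by D. Kielak, J. Eur. Math. Soc. 21 (2019), 3191--3197.

\bibitem{bei-fon98} K. I. Beidar, Y. Fong, On radicals of monomial algebras, Comm. Algebra 26 (1998), 3913--3919.

\bibitem{bel-you11} J. P. Bell, A. A. Young, On the Kurosh problem for algebras over a general field, arXiv:1102.0362.

\bibitem{bel-gat96} A. Belov, T. Gateva-Ivanova, Radicals of monomial algebras, in: First International Tainan--Moscow Algebra Workshop, de Gruyter, 1996.

\bibitem{bpr10} J. Berstel, D. Perrin, C. Reutenauer, Codes and Automata, Cambridge University Press, 2010.

\bibitem{erd-rad60} P. Erd\H{o}s, R. Rado, Intersection theorems for systems of sets, J. London Math. Soc. 35 (1960), 85--90.

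\bibitem{ers11} M. Ershov, Kazhdan quotients of Golod--Shafarevich groups, with appendices by A. Jaikin-Zapirain, Proc. London Math. Soc. 102 (2011), 599--636.

\bibitem{gol64} E. S. Golod, On nil-algebras and finitely approximable $p$-groups, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 273--276.

\bibitem{gri84} R. I. Grigorchuk, Degrees of growth of finitely generated groups and the theory of invariant means, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939--985.

\bibitem{haa16} U. Haagerup, A new look at $C^{\ast}$-simplicity and the unique trace property of a group, in: Operator Algebras and Applications, Abel Symp. 12, Springer, 2016.

\bibitem{kap70} I. Kaplansky, ``Problems in the theory of rings'' revisited, Amer. Math. Monthly 77 (1970), 445--454.

\bibitem{ken20} M. Kennedy, An intrinsic characterization of $C^{\ast}$-simplicity, Ann. Sci. \'{E}c. Norm. Sup\'{e}r. 53 (2020), 1105--1119.

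\bibitem{kes59} H. Kesten, Full Banach mean values on countable groups, Math. Scand. 7 (1959), 146--156.

\bibitem{lee-sch83} D. B. Leep, W. M. Schmidt, Systems of homogeneous equations, Invent. Math. 71 (1983), 539--549.

\bibitem{len-smo07} T. H. Lenagan, A. Smoktunowicz, An infinite dimensional affine nil algebra with finite Gelfand--Kirillov dimension, J. Amer. Math. Soc. 20 (2007), 989--1001.

\bibitem{okn91} J. Okni\'{n}ski, Semigroup Algebras, Marcel Dekker, 1991.

\bibitem{ols-osi14} A. Yu. Olshanskii, D. V. Osin, $C^{\ast}$-simple groups without free subgroups, Groups Geom. Dyn. 8 (2014), 933--983.

\bibitem{pas77} D. S. Passman, The Algebraic Structure of Group Rings, Wiley, 1977.

\bibitem{pec49} L. G. Peck, Diophantine equations in algebraic number fields, Amer. J. Math. 71 (1949), 387--402.

\bibitem{puc93} E. R. Puczy\l owski, Some questions concerning radicals of associative rings, in: Theory of Radicals (Szeksz\'{a}rd, 1991), North-Holland, 1993, 209--227.

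\bibitem{sid97} S. Sidki, A primitive ring associated to a Burnside $3$-group, J. London Math. Soc. 55 (1997), 55--64.

\bibitem{sid09} S. N. Sidki, Functionally recursive rings of matrices---two examples, J. Algebra 322 (2009), 4408--4429.

\bibitem{sip-spi96} M. Sipser, D. A. Spielman, Expander codes, IEEE Trans. Inform. Theory 42 (1996), 1710--1722.

\bibitem{smo14} A. Smoktunowicz, Infinite dimensional, affine nil algebras $A\otimes A^{op}$ and $A\otimes A$ exist, arXiv preprint, 2014.

\bibitem{woo98} T. D. Wooley, On the local solubility of Diophantine systems, Compositio Math. 111 (1998), 149--165.

\end{thebibliography}

\end{document}
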